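\documentclass[a4paper,reqno,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.4cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hb}[1]{\mathcal{H}_{#1,1}}
\newcommand{\Rel}{\mathcal{R}}
\newcommand{\Sy}{\mathfrak{S}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\std}{std}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\dlk}{lk{\downarrow}}

\numberwithin{equation}{section}

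\begin{document}

\title[Secondary stability for handlebody groups]{Secondary homological stability for handlebody groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\Hb{g}$ be the mapping class group of a genus $g$ handlebody relative to a disc in its boundary. We prove that the failure of rational homological stability for these groups is itself stable: there is a map
$H_{d-2}(\Hb{g-3},\Hb{g-4};\Q)\to H_d(\Hb{g},\Hb{g-1};\Q)$
that is an isomorphism for $5d\le 4g-11$. We also compute the first of these groups that do not vanish, namely $H_{2k}(\Hb{3k},\Hb{3k-1};\Q)\cong\Q$ for all $k$, and we deduce that $H_{4i+1}(\Hb{6i+1};\Q)\neq0$ for all $i\ge0$. The main tool is a Degree Theorem for systems of discs, proved using discrete Morse theory.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $V_g$ be an oriented $3$-dimensional handlebody of genus $g$. The \emph{handlebody group} $\Hb{g}$ is the group of isotopy classes of diffeomorphisms of $V_g$ that fix a chosen disc in $\partial V_g$ pointwise. We write $\mathcal{H}_g$ for the orientation-preserving version with no disc. Boundary connected sum with a solid torus gives a \emph{stabilization} map $\Hb{g-1}\to\Hb{g}$, and its failure to be a rational homology isomorphism is measured by
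$$\Rel_{g,d}:=H_d(\Hb{g},\Hb{g-1};\Q).$$
By convention $\Rel_{0,d}$ is the homology of a point, and $\Rel_{g,d}=0$ for $g<0$.

Homological stability says that $\Rel_{g,d}=0$ when $g$ is large compared to $d$. This paper is about what happens once these groups stop vanishing. We prove that, in a linear range, they are periodic in $(g,d)$ with period $(3,2)$, and that they are not zero. This phenomenon is called \emph{secondary homological stability}.

\medskip

Here is the background. Hatcher and Wahl \cite{HW10} proved that stabilization is an isomorphism on integral $H_d$ for $g\ge 2d+2$, and that $H_d(\Hb{g})\cong H_d(\mathcal{H}_g)$ for $g$ large. Lindell and Souli\'e \cite{LS25} extended stability to twisted coefficients. The odd Miller--Morita--Mumford classes $\kappa_{2i+1}$ vanish on $\mathcal{H}_g$ \cite{GT11}, and Hatcher has announced that the even ones freely generate the stable rational cohomology; we will not use this announcement. Outside the stable range, the abelianizations are known \cite[Section~2]{IS15}, and parts of the rational cohomology have been studied through Hodge theory and graph complexes \cite{HP23,BBW23}. We know of no previous description of the groups $\Rel_{g,d}$ near the boundary of the stable range. For mapping class groups of surfaces, secondary stability was discovered by Galatius, Kupers and Randal-Williams \cite{GKR19}, with slope $3/4$ integrally and $4/5$ rationally. Our main result is the rational analogue for handlebodies, with the same slope.

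\begin{theorem}[Secondary stability]\label{thm:secondary}
There are maps
$$\varphi\colon \Rel_{g-3,d-2}\to\Rel_{g,d}$$
that are surjective if $4d\le 3g-1$ or $5d\le 4g-6$, and are isomorphisms if $4d\le 3g-5$ or $5d\le 4g-11$.
\end{theorem}

The second theorem shows that this is not a statement about zero groups. It also says, in each case, how stability fails.

\begin{theorem}[The first unstable groups]\label{thm:edge}
We have $\Rel_{g,d}=0$ for $3d<2g$, and $\Rel_{3k,2k}\cong\Q$ for every $k\ge0$. For $k\ge 1$ the maps
$$s_d\colon H_d(\Hb{3k-1};\Q)\to H_d(\Hb{3k};\Q)$$
behave as follows.
\begin{enumerate}
\item If $k$ is even then $s_{2k}$ has one-dimensional cokernel and $s_{2k-1}$ is injective.
\item If $k$ is odd then $s_{2k}$ is surjective and $s_{2k-1}$ has one-dimensional kernel.
\end{enumerate}
\end{theorem}

\begin{corollary*}
For every $i\ge0$ there is a class in $H_{4i+1}(\Hb{6i+1};\Q)$ whose image in $H_{4i+1}(\Hb{6i+2};\Q)$ is not zero, and whose image in $H_{4i+1}(\Hb{6i+3};\Q)$ is zero.
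\end{corollary*}

The alternation in Theorem~\ref{thm:edge} is a feature of handlebodies. For surfaces, the rational secondary stabilization is multiplication by a class dual to $\kappa_1$. For handlebodies $\kappa_1$ vanishes, and $\varphi$ comes from a relative class that does not lift to the absolute homology. Its even powers do lift, and its odd powers produce the classes in the corollary.

Our method comes from $\Aut(F_n)$. Hatcher and Vogtmann \cite{HV98} filtered Auter space by the \emph{degree} of a graph. They proved that the filtration is highly connected, which is their Degree Theorem, and obtained stability by finding small wedge summands at the basepoint of any graph of low degree. McEwen and Zaremsky \cite{MZ14} reproved the Degree Theorem using a height function built from distances to the basepoint, and Zaremsky \cite{Zar12} adapted this function to partially symmetric automorphisms. We apply the same function to the dual graphs of systems of discs in $V_g$. The resulting Degree Theorem gives a spectral sequence whose first page is a free graded-commutative algebra, and the descending links are explicit enough for us to list its generators in low genus. The construction of $\varphi$, the counting of generators by slope, and the use of Morita's relations to detect unstable classes follow ideas of \cite{GKR19}. The degree filtration takes the place of the $E_2$-cell structures used there.

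In Section~\ref{sec:space} we describe the complex of simple disc systems and its filtration by degree. Section~\ref{sec:height} introduces the height function. In Section~\ref{sec:stability} we deduce the results above from the Degree Theorem, Theorem~\ref{thm:degree}, and from a description of the descending links, Corollary~\ref{cor:dlk}. These two are proved in Section~\ref{sec:connectivity}, which does not depend on Section~\ref{sec:stability}. Homology has rational coefficients unless we say otherwise.

\section{Disc systems and our space of interest}\label{sec:space}

We take $V_g$ to be the box $[0,g]\times[0,1]^2$ with one $1$-handle attached to the top face over each unit square. Let $S_g$ be the top face together with the handles, a surface of genus $g$ with one boundary component. The rest of $\partial V_g$ is the fixed disc. Placing boxes side by side gives strictly associative homomorphisms $\Hb{g}\times\Hb{g'}\to\Hb{g+g'}$.

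\medskip
\noindent\textbf{Simple disc systems:} A \emph{meridian} is an isotopy class of simple closed curves in $S_g$ that bound discs in $V_g$, and are neither trivial in $S_g$ nor parallel to $\partial S_g$. A set $\mu$ of disjoint meridians is a \emph{simple system} if it cuts $S_g$ into planar \emph{pieces}, or equivalently if the corresponding discs cut $V_g$ into balls. Let $K_g$ be the geometric realization of the poset of simple systems, ordered by inclusion. For $g=0$ it is a point, given by the empty system.

\begin{proposition}[\cite{Gia11}; see also \cite{HP23,PW24}]\label{prop:contractible}
The complex $K_g$ is contractible.
\end{proposition}

The \emph{dual graph} $\Gamma_\mu$ has a vertex for each piece and an edge for each meridian in $\mu$. It has rank $g$. Its basepoint $p$ is the \emph{base piece}, the piece containing $\partial S_g$. We call the boundary components of a piece, other than $\partial S_g$, its \emph{holes}; they correspond to half-edges. For $g\geq1$ we have $\val(p)\ge2$, and $\val(v)\ge3$ for $v\ne p$.

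A subset of $\mu$ is simple exactly when the omitted edges form a forest $F$, and then its dual graph is $\Gamma_\mu/F$. We call this a \emph{blow-down}. In the other direction, every essential non-peripheral curve in a piece is a meridian, so the simple systems containing $\mu$ are obtained by adding arbitrary systems of such curves. We call this a \emph{blow-up}.

\medskip
\noindent\textbf{Degree:} As in \cite{HV98}, the \emph{degree} of $\mu$ is
$$d_0(\mu):=2g-\val(p)=\sum_{v\neq p}(\val(v)-2).$$
A blow-down lowers the degree if the forest meets $p$, and otherwise changes neither the degree nor the base piece. Let $K_{g,k}$ be the subcomplex of $K_g$ spanned by the systems of degree at most $k$. To avoid a clash of terms, we refer to the homological grading as \emph{dimension}.

\medskip
\noindent\textbf{A filtered algebra:} Consider the category whose objects are the simple systems in $V_g$, and in which a morphism $\mu\to\nu$ is an element $f\in\Hb{g}$ with $f(\mu)\subseteq\nu$. Its nerve is the homotopy orbit space of $\Hb{g}$ acting on $K_g$. Let $C_g$ be the complex of normalized rational chains on this nerve. By Proposition~\ref{prop:contractible},
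$$H_d(C_g)=H_d(\Hb{g}).$$
Let $F_kC_g$ be the subcomplex given by the systems of degree at most $k$.

If $\mu$ and $\mu'$ are simple systems in $V_g$ and $V_{g'}$, then $\mu\cup\mu'$ is a simple system in $V_{g+g'}$. Its dual graph is $\Gamma_\mu\vee\Gamma_{\mu'}$, so degrees add. With the shuffle product, $C:=\bigoplus_gC_g$ is therefore a filtered differential graded algebra. The filtration is finite in each genus. The unique simple system in $V_1$ is a $0$-cycle $\sigma\in F_0C_1$, and right multiplication by $\sigma$ induces stabilization.

For a filtered complex $X$ we write $E(X)=\bigoplus_kH_*(F_kX/F_{k-1}X)$ for the first page of its spectral sequence, and $\partial_1$ for the first differential. We abbreviate $E(C)$ to $E$. It is an algebra graded by genus $g$, dimension $d$ and degree $k$, and $\partial_1$ is a derivation that lowers $d$ and $k$ by one. By the \emph{bidegree} of an element we mean $(g,d)$.

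\medskip
\noindent\textbf{Branches:} Let $B$ be the base piece of some simple system, with $r$ holes. Cutting the corresponding ball out of $V_g$ leaves a disjoint union of handlebodies $W_1,\dots,W_w$, which we call \emph{branches}. They are attached to the ball along $r$ discs, called \emph{feet}. A meridian with $B$ on both sides gives a branch $D^2\times[0,1]$ with two feet, which we call a \emph{handle}. If a branch $W$ has genus $\gamma$ and $s$ feet, put
$$n(W):=\gamma+s-1\qquad\text{and}\qquad k(W):=2\gamma+s-2.$$
Then $g=\sum_j n(W_j)$, and the systems with base piece $B$ have degree $\sum_jk(W_j)$. The branches correspond to the wedge summands of the dual graph at $p$.

Let $P_B$ be the poset of simple systems that miss the interior of $B$. Let $P'_B$ consist of those that omit at least one hole of $B$, and put $Z_B:=|P_B|/|P'_B|$. A simplex of $K_{g,k}$ that is not in $K_{g,k-1}$ is a chain whose largest element has degree $k$, and this element has a well-defined base piece. Hence
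\begin{equation}\label{eq:strata}
K_{g,k}/K_{g,k-1}=\bigvee_B Z_B,
\end{equation}
where $B$ runs over the base pieces with $2g-k$ holes.

An embedded cycle in a dual graph lies in a single wedge summand. So whether a subset is simple can be checked one branch at a time, and $P_B=\prod_jP_{W_j}$ for posets $P_{W_j}$ depending only on the branches. Let $P_W'\subseteq P_W$ consist of the elements that omit a foot, and put $Z_W:=|P_W|/|P'_W|$. Then
\begin{equation}\label{eq:smash}
Z_B=Z_{W_1}\wedge\dots\wedge Z_{W_w}.
\end{equation}
For a handle, $Z_W=S^0$. If $W$ has only one foot then this foot is a separating edge, which can be omitted or restored freely. In that case $P_W=P'_W\times\{0<1\}$ and $Z_W$ is contractible.

\section{A height function}\label{sec:height}

The function below is the one used on Auter space in \cite{MZ14}. It is the case of the function in \cite[Section~3]{Zar12} with no distinguished cycles.

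\begin{definition}[Levels and height]
Let $\Gamma$ be a connected graph with basepoint $p$. The \emph{level} of a vertex is its distance from $p$, and $\Lambda_i$ is the set of vertices of level $i$. A half-edge at a vertex of level $i$ is \emph{lower} if its edge leads to level $i-1$. The \emph{level} $D(F)$ of a non-empty forest $F$ is the least level of an endpoint of one of its edges. Put
$$n_i:=-|\Lambda_i|,\qquad d_i:=\sum_{v\notin\Lambda_i}(\val(v)-2),\qquad h(\Gamma):=(d_0,n_1,d_1,n_2,d_2,\dots),$$
with the lexicographic order. For a simple system $\mu$ put $h(\mu):=h(\Gamma_\mu)$.
\end{definition}

Call a non-empty forest $F$ \emph{good} if no component of $F$ contains two vertices of level $D(F)$.

\begin{lemma}[Descending blow-downs]\label{lem:down}
Let $F$ be a non-empty forest in $\Gamma=\Gamma_\mu$. If $F$ is good then $h(\Gamma/F)<h(\Gamma)$, and otherwise $h(\Gamma/F)>h(\Gamma)$.
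\end{lemma}

\begin{proof}
Let $i=D(F)$. Collapsing $F$ does not affect the vertices of level less than $i$ or their valencies, and $\Lambda_i(\Gamma/F)$ is the image of $\Lambda_i(\Gamma)$. Since $\sum_v(\val(v)-2)=2g-2$ is constant, the entries $n_j$ and $d_j$ with $j<i$ do not change. If $F$ is not good then $n_i$ increases. If $F$ is good then $n_i$ does not change. In this case some vertex of level $i$ absorbs a vertex of higher level, which has valency at least three, so $d_i$ decreases.
\end{proof}

Let $v\ne p$ be a vertex of $\Gamma_\mu$. Call a hole of the piece $v$ \emph{lower} if its half-edge is lower. An essential non-peripheral curve in this piece is \emph{splitting} if it has lower holes on both sides. No curve in the base piece is splitting.

\begin{lemma}[Descending blow-ups]\label{lem:up}
Let $\nu\supsetneq\mu$, and let $i$ be the least level of a piece of $\mu$ containing a curve of $\nu\setminus\mu$. Then $h(\nu)<h(\mu)$ if and only if $\nu\setminus\mu$ contains a splitting curve in a piece of level $i$.
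\end{lemma}

\begin{proof}
Let $F$ be the forest in $\Gamma_\nu$ dual to $\nu\setminus\mu$. The description of levels in the previous proof shows that $D(F)=i$. By Lemma~\ref{lem:down}, we have $h(\nu)<h(\mu)$ if and only if some component $T$ of $F$ has two vertices of level $i$. This is impossible for $i=0$. For $i>0$, let $T$ be a component that collapses to a vertex $v$ of level $i$. The vertices of $T$ of level $i$ are those that carry a lower half-edge of $v$. There are at least two of them exactly when some edge of $T$ separates lower half-edges of $v$, that is, when the corresponding curve is splitting.
\end{proof}

\noindent\textbf{The up-link and down-link:} The function $h$ is $\Hb{g}$-invariant and takes finitely many values on $K_g$. By Lemma~\ref{lem:down}, adjacent vertices have different heights. The \emph{descending link} $\dlk(\mu)$ is the subcomplex of the link of $\mu$ spanned by the vertices of smaller height. Adding vertices in order of height builds $K_g$ equivariantly by coning off descending links \cite{BB97}. Since $d_0$ is the first entry of $h$, each $K_{g,k}$ is a stage of this process.

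Every blow-down of $\mu$ is contained in every blow-up of $\mu$. So $\dlk(\mu)$ is the join of the \emph{down-link}, spanned by the descending blow-downs, and the \emph{up-link}, spanned by the descending blow-ups. The down-link is the poset $P(\Gamma_\mu)$ of good forests, exactly as in Auter space. The up-link is different, and is infinite in general. We will describe it using the subcomplexes $\Sigma(v)$ of the curve complexes of the pieces $v\neq p$ that are spanned by the splitting curves.

\section{Secondary stability}\label{sec:stability}

In this section we assume Corollary~\ref{cor:dlk} and Theorem~\ref{thm:degree}. We first determine the structure of the algebra $E$, and then list its generators of small slope.

Let $I$ be a finite set with $|I|\ge2$. Let $W$ be the branch of genus $\gamma$ whose feet are parametrized discs labeled by $I$, and let $G_W$ be its mapping class group relative to the feet. Define
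$$N_\gamma(I):=\widetilde H_*^{G_W}(Z_W).$$
This is a graded representation of the symmetric group of $I$. Attaching $W$ alone to a ball and using \eqref{eq:strata}, we see that $Z_W$ is a wedge summand of $K_{n(W),k(W)}/K_{n(W),k(W)-1}$. The Degree Theorem now shows that
\begin{equation}\label{eq:branchbound}
N_\gamma(I)\text{ vanishes in dimensions less than }k(W)=n(W)-1+\gamma.
\end{equation}

Let $\Conf_I$ be the space of injections $I\to\R^2$, and for non-empty $J$ let $L(J):=H_{|J|-1}(\Conf_J)$. By Cohen's computation \cite{Coh76}, placing configurations side by side gives an equivariant isomorphism
\begin{equation}\label{eq:cohen}
H_*(\Conf_I)\cong\bigoplus_\pi\ \bigotimes_{J\in\pi}L(J),
\end{equation}
where $\pi$ runs over the partitions of $I$. For $|J|=2$ the representation $L(J)$ is trivial and one-dimensional. For $|J|=3$ it is the two-dimensional irreducible representation. For $|J|\ge3$ it has no invariants, since braid groups have no rational homology above dimension one.

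\begin{definition}[Diagrams]
A \emph{diagram} is a finite set $I$ of feet with two partitions. The blocks of the first are called \emph{branches}; each has at least two elements and is assigned a genus. The blocks of the second are called \emph{clusters}. The \emph{incidence graph} has a vertex for each branch and each cluster, and an edge for each foot. The \emph{value} of a diagram is the space of coinvariants of
$$\bigotimes_{\text{branches }J}N_{\gamma(J)}(J)\ \otimes\bigotimes_{\text{clusters }J}L(J)$$
under the automorphism group of the diagram, with the usual Koszul signs. We place it in genus $\sum n(W)$ and degree $\sum k(W)$, the sums being over the branches. Let $U$ be the direct sum of the values of all isomorphism classes of non-empty diagrams with connected incidence graph.
\end{definition}

\begin{proposition}[The first page]\label{prop:page}
The algebra $E$ is the free graded-commutative algebra $\Sym(U)$. Moreover $U_{g,d}=0$ for $d<g-1$. A connected diagram contributes to $U_{g,g-1}$ only if its incidence graph is a tree and all its branches have genus zero, and then only through the part of each $N_0(J)$ in dimension $|J|-2$.
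\end{proposition}

\begin{proof}
By \eqref{eq:strata}, $E$ is the homology of the groupoid of pairs $(V_g,B)$ with coefficients in the reduced chains of $Z_B$. By \eqref{eq:smash}, we may discard any $B$ having a branch with only one foot.

Let $B$ have $r$ holes, and consider the subgroup of $\Hb{g}$ that preserves $B$ and each of its holes. By the usual description of the stabilizer of a multicurve \cite[Section~3.6]{FM12}, it is the quotient of $\mathrm{Mod}(B)\times\prod_jG_{W_j}$ that identifies the two Dehn twists at each foot. Now $\mathrm{Mod}(B)$ is the product of the pure braid group $\pi_1(\Conf_r)$ with the group $\Z^r$ of twists about the holes. So the subgroup is
$$\pi_1(\Conf_r)\times\prod_jG_{W_j},$$
and the first factor acts trivially on $Z_B$.

Let $\mathcal{W}_r$ be the groupoid of disjoint unions of branches, each with at least two feet, whose feet are parametrized and labeled by $\{1,\dots,r\}$. Given such a union and a configuration of $r$ points in the top face of a box, we can glue the feet to small round discs centered at the points. By the previous paragraph, this gives an equivalence from the homotopy quotient of $\Pi_1(\Conf_r)\times\mathcal{W}_r$ by the symmetric group $\Sy_r$ to the groupoid of the remaining pairs $(V_g,B)$ with $r$ holes. The K\"unneth formula and \eqref{eq:smash} give
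$$E\cong\bigoplus_{r\ge 0}\Big(H_*(\Conf_r)\otimes\bigoplus\ \bigotimes_{\text{branches }J}N_{\gamma(J)}(J)\Big)_{\Sy_r}.$$
The inner sum is over the partitions of $\{1,\dots,r\}$ into branches and the choices of their genera. The product of $C$ places the configurations side by side and takes the disjoint union of the branches. By \eqref{eq:cohen}, $E$ is thus the sum of the values of all diagrams, with product given by disjoint union. A diagram decomposes uniquely into connected diagrams, so $E=\Sym(U)$.

Now take a connected diagram with $r$ feet, $w$ branches and $m$ clusters. The incidence graph is connected, so $r\ge w+m-1$, with equality only for a tree. The clusters contribute dimension $r-m\ge w-1$. By \eqref{eq:branchbound} the branches contribute at least $g-w+\sum\gamma(J)$. The remaining claims follow.
\end{proof}

Write $N(s)$ for the part of $N_0(\{1,\dots,s\})$ in dimension $s-2$, and $\std_s$ for the standard $(s-1)$-dimensional representation of $\Sy_s$.

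\begin{lemma}[Small branches]\label{lem:small}
We have $N(2)=\Q$ with trivial action, and $N(3)=\std_3$. Also
$$N(4)_{\Sy_4}=0,\qquad \dim N(4)_{\Sy_3}\le1,\qquad N(5)_{\Sy_5}=0.$$
\end{lemma}

\begin{proof}
Let $W$ be a ball with $s$ feet. For $s=2$ we have $Z_W=S^0$. For $s=3$, the poset $P_W$ consists of the set of all three feet together with its three subsets of size two. These subsets form $P_W'$, so $\widetilde H_1(Z_W)=\std_3$, and $G_W$ acts trivially.

Let $s\in\{4,5\}$ and let $Q\le\Sy_s$ be one of the subgroups in the statement. Let $G$ be the mapping class group of $W$ in which the feet may be permuted by $Q$, so that $N(s)_Q=\widetilde H^G_{s-2}(Z_W)$. Attach $W$ to a ball. By Lemma~\ref{lem:up}, a descending blow-up adds no curve to the base piece. So the descending link of any $\mu\in P_W\setminus P'_W$ lies in $|P_W|$, and $|P_W|$ is obtained from $|P_W'|$ by coning off these links. They are $(s-4)$-connected by Corollary~\ref{cor:dlk}. Hence
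\begin{equation}\label{eq:morsebound}
\dim N(s)_Q\le\sum_{\mu}\dim \widetilde H_{s-3}(\dlk(\mu))_{G_\mu},
\end{equation}
where $\mu$ runs over representatives for the $G$-orbits in $P_W\setminus P_W'$, and $G_\mu$ is the stabilizer.

By Corollary~\ref{cor:dlk}, we need only consider those $\mu$ for which every vertex $v\ne p$ has at least two lower half-edges. Then every vertex carrying a foot carries at least two, so there are at most two such vertices. The vertices other than $p$ span a tree, and any vertex meeting at most two edges of this tree carries a foot. So the tree has at most two vertices.

Suppose it has two. One of them, say $v$, has valency three and carries two feet that are interchanged by a transposition in $Q$. (If $s=4$ then both vertices carry two feet, and $\Sy_3$ moves both feet of one of them.) A half twist in the pair of pants $v$ realizes this transposition and lies in $G_\mu$. It acts trivially on the up-link, since it is supported in a piece containing no curves. Let $\epsilon$ be the edge of the tree. The map $F\mapsto F\setminus\{\epsilon\}$ is an equivariant deformation retraction of $P(\Gamma_\mu)$ onto the join of the set of feet at $v$ with the set of the other feet. The half twist acts by $-1$ on the reduced homology of this join. So $\mu$ contributes nothing to \eqref{eq:morsebound}.

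Suppose the tree has one vertex. The down-link is then the set of $s$ feet, and the up-link is the whole curve complex of the $s$-holed sphere. So
$$\widetilde H_{s-3}(\dlk(\mu))=\std_s\otimes\St_s,$$
where $\St_s$ is the Steinberg module of the $s$-punctured sphere. By Harer's duality theorem \cite{Har86}, the coinvariants of $\St_s$ under the pure mapping class group are $H^{s-3}(\mathcal{M}_{0,s})$. This is the two-dimensional irreducible representation of $\Sy_4$ for $s=4$, and the six-dimensional irreducible representation of $\Sy_5$ for $s=5$ \cite{Get95}. Neither is isomorphic to $\std_s$, so the contribution is zero for $Q=\Sy_s$. On restriction to $\Sy_3$ we have $H^1(\mathcal{M}_{0,4})\cong\std_3$ and $\std_4\cong\Q\oplus\std_3$, so the contribution for $Q=\Sy_3$ is one.
\end{proof}

\begin{lemma}[Detecting generators at the basepoint]\label{lem:generators}
The spaces $U_{1,0}$, $U_{2,1}$ and $U_{3,2}$ are one-dimensional. They are spanned by $\sigma$, by a class $b$ of degree $0$, and by a class $c$ of degree $1$. Moreover $\dim U_{4,3}\le5$.
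\end{lemma}

\begin{proof}
We list the diagrams allowed by Proposition~\ref{prop:page}. All branches are balls, and a ball with $s$ feet contributes $s-1$ to the genus. Write $\mathsf{H}$ for a handle and $\Theta$ for a ball with three feet. We mention only clusters with at least two feet. A cluster of size two and a branch $\Theta$ both contribute odd dimension, so interchanging two of either introduces a sign.

In genus one there is a single handle, which gives $\sigma$. In genus two, a single $\Theta$ gives $N(3)_{\Sy_3}=0$, and two handles joined by a cluster give a one-dimensional space. Its generator $b$ is the class of the pure braid that takes a foot of one handle around a foot of the other.

In genus three, a ball with four feet gives $N(4)_{\Sy_4}=0$. Three handles meeting in one cluster give $L(3)_{\Sy_3}=0$. Three handles in a row give zero, since reversing the row interchanges two odd clusters and so acts by $-1$. The only other diagram is a $\Theta$ joined to a handle. Its value is $N(3)_{\Sy_2}\cong\Q$, and it has degree $k(\Theta)=1$.

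In genus four the diagrams are the following.
\begin{center}
\begin{tabular}{l|l|c}
branches & how they are joined & dimension of the value\\ \hline
five feet & & $0$\\
four feet, $\mathsf{H}$ & one cluster of size two & $\le1$\\
$\Theta,\Theta$ & one cluster of size two & $0$\\
$\Theta,\mathsf{H},\mathsf{H}$ & one cluster of size three & $1$\\
$\Theta,\mathsf{H},\mathsf{H}$ & in a row, $\Theta$ in the middle & $1$\\
$\Theta,\mathsf{H},\mathsf{H}$ & in a row, $\Theta$ at an end & $1$\\
$\mathsf{H},\mathsf{H},\mathsf{H},\mathsf{H}$ & one cluster of size four & $0$\\
$\mathsf{H},\mathsf{H},\mathsf{H},\mathsf{H}$ & clusters of sizes three and two & $1$\\
$\mathsf{H},\mathsf{H},\mathsf{H},\mathsf{H}$ & in a row & $0$
\end{tabular}
\end{center}
The first two lines come from Lemma~\ref{lem:small}. In the third and the last, the reflection interchanges two odd factors and acts by $-1$. The seventh is $L(4)_{\Sy_4}$. The four entries equal to $1$ hold because $\std_3$ restricts to the regular representation of $\Sy_2$. The total is at most five.
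\end{proof}

\begin{lemma}[Cancelling $b$]\label{lem:rho}
There is an element $\rho\in U_{2,2}$ of degree $1$ with $\partial_1\rho\equiv b\pmod\sigma$.
\end{lemma}

\begin{proof}
Let $\{x,y\}$ be a system of degree $0$ in $V_2$. Its base piece has four holes. Let $z$ be a curve in this piece enclosing one foot of $x$ and one foot of $y$. The Dehn twist $T_z$ differs from the pure braid defining $b$ by powers of $T_x$ and $T_y$. So the class of $T_z$ at the object $\{x,y\}$ is $\pm b$ modulo $\sigma U_{1,1}$.

The dual graph of $\{x,y,z\}$ is a theta graph, which has degree $1$, and $T_z$ fixes this system. Hence in $H_1(F_1C_2)$ the class of $T_z$ at $\{x,y\}$ equals its class at $\{x,z\}$. The latter system has degree $0$, and there $T_z$ is the twist about one of the two handles, so its class lies in $\sigma U_{1,1}$.

The kernel of $H_1(F_0C_2)\to H_1(F_1C_2)$ is the image of $\partial_1$. So there is $\rho\in E_{2,2}$ of degree $1$ with $\partial_1\rho\equiv b\pmod\sigma$. Everything in genus one has degree $0$, so no decomposable element of genus two has degree $1$. Thus $\rho\in U$.
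\end{proof}

Choose a homogeneous complement $U'$ in $U$ to the span of $\sigma$, $b$, $\rho$ and $c$. By Proposition~\ref{prop:page} and Lemma~\ref{lem:generators},
\begin{equation}\label{eq:slopes}
U'_{g,d}\ne0\quad\text{implies}\quad d\ge g,\ \text{ or }\ g\ge4\text{ and }d=g-1.
\end{equation}

Let $M:=C\oplus Cu$ be the left dg $C$-module with $\partial u=\sigma$, where $u$ has bidegree $(1,1)$ and lies in filtration $0$. This is the mapping cone of stabilization, so $H_{g,d}(M)=\Rel_{g,d}$. Multiplication by $\sigma$ is injective on $E$. Hence $E(M)=E/(\sigma)$, with the differential induced from $E$.

\begin{lemma}[Bounding the second page]\label{lem:cancel}
The homology of $(E/(\sigma),\partial_1)$ is at most as large, in each bidegree, as $\Q[c]\otimes\Sym(U')$. If $\partial_1c\equiv0\pmod\sigma$, then the homology of $(E/(\sigma,c),\partial_1)$ is at most as large as $\Sym(U')$.
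\end{lemma}

\begin{proof}
In both algebras we have $\partial_1\rho=b$ and $\partial_1b=0$. As $b$ is odd and $\rho$ is even, they generate a subalgebra $A$ with homology $\Q$. Filter by the genus contributed by the other generators. Since $\partial_1$ is a derivation that preserves the total genus, it does not increase this filtration. The associated graded complex is the tensor product of $A$ with the free algebra on the other generators, the latter carrying some differential. The claims follow from the K\"unneth formula.
\end{proof}

\begin{proposition}[Ordinary stability]\label{prop:primary}
We have $\Rel_{g,d}=0$ for $3d<2g$, and $\dim\Rel_{3k,2k}\le1$.
\end{proposition}

\begin{proof}
The class $c$ lies on the line $3d=2g$. By \eqref{eq:slopes}, all of $U'$ satisfies $3d>2g$. Now apply Lemma~\ref{lem:cancel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:secondary}]
We first note that $E(M)$ vanishes in bidegrees $(3,1)$ and $(4,2)$. Indeed, a monomial with $g-d=2$ that is not divisible by $\sigma$ has at least two factors with $d=g-1$, and each of these has genus at least two. So there is no such monomial in genus three. In genus four the only one is $b^2$, which is zero because $b$ is odd.

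In particular $\partial_1c=0$ in $E(M)$, and $H_{3,1}(F_0M)=0$. Since $c$ has degree $1$, there is a cycle $\lambda\in F_1M$ of bidegree $(3,2)$ that represents $c$ in $E(M)$. Also $H_{4,2}(F_1M)=0$, so there is $w\in F_1M$ of bidegree $(4,3)$ with $\partial w=\sigma\lambda$. Define
$$\varphi\colon M\to M,\qquad \varphi(x+yu):=x\lambda+yw\quad\text{for }x,y\in C.$$
This is a map of left dg $C$-modules of bidegree $(3,2)$, and it raises the filtration by at most one. The induced map on $E(M)=E/(\sigma)$ is $E$-linear and sends $1$ to $c$, so it is multiplication by $c$. It is injective, since $c$ is an even generator.

Let $M'$ be the mapping cone of $\varphi$, with the filtration of the source shifted by one. Then $E(M')=E/(\sigma,c)$, with the differential induced from $E$. By Lemma~\ref{lem:cancel}, $H_{g,d}(M')$ vanishes wherever $\Sym(U')$ does.

By \eqref{eq:slopes}, all of $U'$ satisfies $4d\ge3g$. So $H_{g,d}(M')=0$ for $4d\le3g-1$. Moreover all of $U'$ satisfies $5d\ge4g$, except for $U_{4,3}$, where $5d=4g-1$. This space lies in odd dimension and is at most five-dimensional, so a non-zero monomial has at most five factors from it. Hence $H_{g,d}(M')=0$ for $5d\le4g-6$ as well. The theorem now follows from the exact sequence
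$$H_{g,d+1}(M')\to\Rel_{g-3,d-2}\xrightarrow{\ \varphi\ }\Rel_{g,d}\to H_{g,d}(M').\qedhere$$
\end{proof}

To prove Theorem~\ref{thm:edge} we must show that $\varphi$ is not nilpotent. We use the Miller--Morita--Mumford classes $\kappa_j\in H^{2j}(\Hb{g};\Z)$, pulled back from the mapping class group of the boundary surface. They are compatible with stabilization. They are also \emph{primitive}, meaning that $\kappa_j$ pulls back to $\kappa_j\otimes1+1\otimes\kappa_j$ on $\Hb{g}\times\Hb{g'}$ \cite{Mil86,Mor87}. We need two further results.
\begin{itemize}
\item For $g\ge2$ the odd classes $\kappa_{2j+1}$ vanish on $\mathcal{H}_g$ \cite[Theorem~A]{GT11}.
\item For $g\ge2$, in the rational cohomology of the mapping class group of a closed surface of genus $g$, every $\kappa_j$ is a polynomial in $\kappa_1,\dots,\kappa_{\lfloor g/3\rfloor}$ \cite{Mor03}.
\end{itemize}
The first assertion of the next lemma is a small part of Hatcher's announced theorem. We prove it using finite cyclic groups, as is done for surfaces in \cite{AKU01}.

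\begin{lemma}[Stable classes that appear late]\label{lem:kappa}
No non-zero polynomial in $\kappa_2,\kappa_4,\dots$ vanishes in $H^*(\Hb{g};\Q)$ for all $g$. For each $i\ge1$ there is a non-zero polynomial $\nu_i$ in these classes, homogeneous of dimension $4i$, that vanishes in $H^{4i}(\Hb{6i-1};\Q)$.
\end{lemma}

\begin{proof}
Suppose $\kappa_{2i}$ vanishes rationally for all $g$. The groups $H^{4i}(\mathcal{H}_g;\Z)$ are finitely generated \cite{McC91}. For large $g$ they are identified with one another and with $H^{4i}(\Hb{g};\Z)$ by stabilization and by forgetting the disc \cite{HW10}. So there is an integer $N\geq 1$ with $N\kappa_{2i}=0$ on $\mathcal{H}_g$ for all large $g$. Let $\ell$ be a large prime, and attach $\ell$ handles to a ball symmetrically about an axis. Then $\Z/\ell$ acts on $V_\ell$ with two fixed points on the boundary, at which it rotates in opposite directions. By the fixed point formula for these classes (see \cite{AKU01}), $\kappa_{2i}$ restricts to $\pm2x^{2i}$, where $x$ generates $H^2(\Z/\ell;\Z)$. This class has order $\ell$, which is a contradiction for $\ell>2N$.

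Now let $R$ be a non-zero homogeneous polynomial relation that holds for all $g$, of least possible dimension $e$. Pull it back to $\Hb{g}\times\Hb{g'}$ with $g$ and $g'$ large. By minimality, the monomials of dimension less than $e$ are linearly independent on each factor. For $4j<e$, the coefficient of $\kappa_{2j}$ in the second factor is $\partial R/\partial\kappa_{2j}$, so this polynomial is zero. Thus $R$ is a multiple of a single $\kappa_{2i}$, which we have just ruled out.

Finally, for $g=6i-1$ we have $\lfloor g/3\rfloor=2i-1$. By the two results quoted above, on $\Hb{6i-1}$ the class $\kappa_{2i}$ equals a polynomial in $\kappa_2,\kappa_4,\dots,\kappa_{2i-2}$. Let $\nu_i$ be the difference.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edge} and its corollary]
The vanishing statement is in Proposition~\ref{prop:primary}. Consider the exact sequence
$$H_d(\Hb{g-1})\to H_d(\Hb{g})\xrightarrow{\ q\ }\Rel_{g,d}\xrightarrow{\ \delta\ }H_{d-1}(\Hb{g-1})\to H_{d-1}(\Hb{g}).$$
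The maps $q$ and $\varphi$ are linear over the algebra $H_*(C)$, and so is $\delta$ up to sign. Put $e_k:=\varphi^k(1)\in\Rel_{3k,2k}$. By Theorem~\ref{thm:secondary}, $e_k$ spans $\Rel_{3k,2k}$.

Let $i\ge1$. By Lemma~\ref{lem:kappa}, the class $\nu_i$ is non-zero in some genus, and this genus is at least $6i$. By Proposition~\ref{prop:primary}, the map $H_{4i}(\Hb{g-1})\to H_{4i}(\Hb{g})$ is onto for $g>6i$. So $\nu_i$ is non-zero on $H_{4i}(\Hb{6i})$. It vanishes on the image of $H_{4i}(\Hb{6i-1})$, which is the kernel of $q$. Since $\Rel_{6i,4i}$ is at most one-dimensional, we conclude that $e_{2i}\ne0$, that $q$ is onto in this bidegree, and that
\begin{equation}\label{eq:detect}
\nu_i(x)\ne0\iff q(x)\ne0\qquad\text{for }x\in H_{4i}(\Hb{6i}).
\end{equation}
This proves (1). If some $e_k$ were zero then so would be all later ones. Hence $\Rel_{3k,2k}\cong\Q$ for every $k$.

Now let $k$ be odd, and suppose that $e_k=q(y)$ for some $y\in H_{2k}(\Hb{3k})$. Then
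$$q(y^2)=y\cdot e_k=y\cdot\varphi^k(1)=\varphi^k(q(y))=e_{2k}\ne0,$$
so $\nu_k(y^2)\ne0$ by \eqref{eq:detect}. On the other hand, $\nu_k$ is a polynomial in primitive classes whose dimensions are divisible by four. Its pullback to $\Hb{3k}\times\Hb{3k}$ therefore has no component in $H^{2k}\otimes H^{2k}$, and so $\nu_k(y^2)=0$. This contradiction shows that $q=0$ in bidegree $(3k,2k)$, and that $\delta(e_k)$ is a non-zero element spanning the kernel of $s_{2k-1}$. This proves (2).

For the corollary, let $k=2i+1$ and choose $z\in H_{4i}(\Hb{6i})$ with $q(z)=e_{2i}$, taking $z=1$ if $i=0$. Then $e_k=\varphi(q(z))=z\cdot e_1$, so $\delta(e_k)=z\cdot\delta(e_1)$. Since $\Rel_{2,1}=0$, we can write $\delta(e_1)=a\sigma$ with $a\in H_1(\Hb{1})$. The class $za\in H_{4i+1}(\Hb{6i+1})$ stabilizes to $\delta(e_k)$, which is not zero and is killed by the next stabilization.
\end{proof}

\section{Connectivity}\label{sec:connectivity}

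It remains to analyze the descending links. The empty space is regarded as $(-2)$-connected. We will use the fact that the join of an $(i-1)$-connected and a $(j-1)$-connected complex is $(i+j)$-connected. We will also use the fact that comparable poset maps are homotopic \cite[Section~1.3]{Qui78}.

\subsection{Connectivity of the down-link}

The down-link depends only on the dual graph. The following is the case of the results of \cite[Section~5.1]{Zar12} with no distinguished cycles, which is due to \cite{MZ14}. The proof is short in this case, so we include it. Here $\Gamma$ is any finite connected basepointed graph, with no condition on valencies, and $P(\Gamma)$ is its poset of good forests.

\begin{proposition}[The down-link]\label{prop:down}
If $\Gamma$ has $V$ vertices then $P(\Gamma)$ is $(V-3)$-connected. If some vertex $u\ne p$ has exactly one lower half-edge then $P(\Gamma)$ is contractible.
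\end{proposition}

\begin{proof}
Loops play no role, and we induct on the number of other edges. If there are none then $V=1$ and there is nothing to prove. Otherwise choose a non-loop edge $\epsilon$ for which the sum of the levels of the endpoints is maximal. If a forest $F$ properly contains $\{\epsilon\}$ then $D(F\setminus\{\epsilon\})=D(F)$, so if $F$ is good then so is $F\setminus\{\epsilon\}$. Let $P_1$ be $P(\Gamma)$ with the element $\{\epsilon\}$ removed, if it is present. The map $F\mapsto F\setminus\{\epsilon\}$ is then a deformation retraction of $P_1$ onto the poset $P_0$ of good forests that do not contain $\epsilon$.

Suppose first that the endpoints of $\epsilon$ have the same level. Then $\{\epsilon\}$ is not good, and deleting $\epsilon$ changes no levels and no lower half-edges. So $P(\Gamma)=P_1\simeq P_0=P(\Gamma\setminus\epsilon)$, and both claims follow by induction.

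Now suppose that $\epsilon$ joins a vertex of level $i$ to a vertex $v$ of level $i+1$. By maximality, every non-loop edge at $v$ leads to level $i$, and every non-empty forest has level at most $i$. If $\epsilon$ is the only non-loop edge at $v$, then $F\cup\{\epsilon\}$ is a good forest whenever $F$ is. In that case the relations $F\subseteq F\cup\{\epsilon\}\supseteq\{\epsilon\}$ contract $P(\Gamma)$.

So assume that $v$ has at least two lower half-edges. Deleting $\epsilon$ changes no levels, so $P_0=P(\Gamma\setminus\epsilon)$. Collapsing $\epsilon$ changes the level of no vertex other than $v$. For a forest $F$ properly containing $\{\epsilon\}$ we therefore have $D(F/\epsilon)=D(F)\le i$, and $F/\epsilon$ is good if and only if $F$ is. Hence the link of $\{\epsilon\}$ in $P(\Gamma)$ is isomorphic to $P(\Gamma/\epsilon)$. Thus $P(\Gamma)$ is obtained from $P_1\simeq P(\Gamma\setminus\epsilon)$ by attaching a cone on $P(\Gamma/\epsilon)$. By induction these two are $(V-3)$-connected and $(V-4)$-connected respectively, which gives the first claim. A vertex $u$ as in the second claim is different from $v$, and still has exactly one lower half-edge in $\Gamma\setminus\epsilon$ and in $\Gamma/\epsilon$. So in that case both posets are contractible, and so is $P(\Gamma)$.
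\end{proof}

\subsection{Connectivity of the up-link}

Fix a simple system $\mu$.

\begin{lemma}[Local to global]\label{lem:join}
The up-link of $\mu$ deformation retracts onto $\mathop{\ast}_{v\ne p}\Sigma(v)$, equivariantly for the stabilizer of $\mu$.
\end{lemma}

\begin{proof}
The barycentric subdivision of the join is the poset of blow-ups that add only splitting curves. By Lemma~\ref{lem:up} all of these are descending, and every descending blow-up adds at least one splitting curve. Discarding the added curves that are not splitting is therefore an order-preserving retraction of the up-link onto this subposet. It is equivariant, and it is bounded above by the identity.
\end{proof}

Consider a sphere with $m\ge3$ holes, of which $\ell\ge2$ are designated as lower. Let $\Sigma(\ell,m)$ be the subcomplex of its curve complex spanned by the curves with lower holes on both sides. For this purpose we may treat holes as punctures. When $\ell=m$ the next lemma is Harer's theorem. We obtain the general case by adding one puncture at a time, as in \cite{Har86,KLS09}.

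\begin{lemma}[Splitting curves]\label{lem:splitting}
The complex $\Sigma(\ell,m)$ is $(m-5)$-connected.
\end{lemma}

\begin{proof}
For $m\le3$ there is nothing to prove. For $m=\ell$ the complex is the whole curve complex, which is $(m-5)$-connected by \cite{Har86}. So it suffices to pass from $\Sigma(\ell,m)$ to $\Sigma(\ell,m+1)$ for $m\ge\max(\ell,3)$. Let $x$ be the new puncture, which is not lower.

Let $A$ be the set of curves that bound a disc containing $x$, one lower puncture, and no other punctures. It is not empty. The elements of $A$ are exactly the vertices of $\Sigma(\ell,m+1)$ that become peripheral when $x$ is forgotten. Let $\Sigma'$ be the subcomplex spanned by the other vertices. Forgetting $x$ gives a simplicial map
$$\pi\colon\Sigma'\to\Sigma(\ell,m).$$
It is the restriction, over $\Sigma(\ell,m)$, of the corresponding forgetful map of curve complexes. For $m\ge4$ every fiber of that map is a tree \cite[Section~7]{KLS09}, so $\pi$ is a homotopy equivalence. For $m=3$ both $\Sigma'$ and $\Sigma(\ell,m)$ are empty.

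No two elements of $A$ are disjoint. The link of $\alpha\in A$ consists of the splitting curves on the other side of $\alpha$. That side is a sphere with $m$ holes, in which $\alpha$ plays the role of a lower hole. So this link lies in $\Sigma'$, and $\pi$ maps it isomorphically onto $\Sigma(\ell,m)$. Hence $\Sigma(\ell,m+1)$ is obtained from $\Sigma'$ by attaching one cone for each $\alpha\in A$, along a subcomplex whose inclusion in $\Sigma'$ is a homotopy equivalence. It follows that
$$\Sigma(\ell,m+1)\simeq\Sigma(\ell,m)\ast A,$$
with $A$ discrete. This is $(m-4)$-connected by induction.
\end{proof}

\begin{corollary}[Connectivity of descending links]\label{cor:dlk}
Let $\mu$ be a simple system of degree $k$. There is a homotopy equivalence
$$\dlk(\mu)\simeq P(\Gamma_\mu)\ast\mathop{\ast}_{v\ne p}\Sigma(v),$$
equivariant for the stabilizer of $\mu$. This complex is $(k-2)$-connected. It is contractible if some vertex $v\ne p$ has exactly one lower half-edge.
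\end{corollary}

\begin{proof}
The equivalence comes from Lemmas~\ref{lem:down} and~\ref{lem:join}, and the last statement from Proposition~\ref{prop:down}. So assume that every $v\neq p$ has at least two lower half-edges, and let $V$ be the number of vertices. Then $\Sigma(v)$ is $(\val(v)-5)$-connected by Lemma~\ref{lem:splitting}, and $P(\Gamma_\mu)$ is $(V-3)$-connected. The connectivity of the join is therefore at least
$$(V-3)+\sum_{v\ne p}(\val(v)-3)=\sum_{v\ne p}(\val(v)-2)-2=k-2.\qedhere$$
\end{proof}

\subsection{Connectivity of sublevel sets}

We can now prove the handlebody version of the theorem of Hatcher and Vogtmann.

\begin{theorem}[Degree Theorem for handlebodies]\label{thm:degree}
For all $g$ and $k\geq 0$, the complex $K_{g,k}$ is $(k-1)$-connected, and $H_j(K_{g,k},K_{g,k-1};\Z)=0$ for $j<k$.
\end{theorem}

\begin{proof}
The complex $K_{g,k}$ is obtained from $K_{g,k-1}$ by coning off the descending links of the systems of degree $k$. These are $(k-2)$-connected by Corollary~\ref{cor:dlk}, which gives the second claim. In the same way $K_g$ is obtained from $K_{g,k}$ by coning off $(k-1)$-connected links, so the pair $(K_g,K_{g,k})$ is $k$-connected. The first claim now follows from Proposition~\ref{prop:contractible}.
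\end{proof}

\begin{remark}[Concluding remarks]
Several questions remain. By Theorem~\ref{thm:secondary}, the group $\Rel_{g+3k,d+2k}$ is independent of $k$ for large $k$, and the limit depends only on $3d-2g$. We have computed this limit only for $3d-2g\le0$. What is it in general? We also do not know whether the slope $4/5$ is optimal. The proof suggests looking first at the differentials that hit $U_{4,3}$ and $U_{5,4}$. Next, the Degree Theorem holds integrally but Proposition~\ref{prop:page} does not, so an integral version of Theorem~\ref{thm:secondary} would need a further idea. Finally, $\kappa_{2i+1}$ vanishes on $\Hb{6i+2}$ by \cite{GT11}, and it is also a polynomial in lower classes by \cite{Mor03}. Is the class in the corollary to Theorem~\ref{thm:edge} detected by a secondary class comparing these two facts?
\end{remark}

\end{document}
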